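\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\XX}{\widetilde{X}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A polynomial sum-product theorem for commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

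\begin{abstract}
We show that a finite $K$-approximate subring $X$ of a commutative ring is covered by $K^C$ cosets of a subring which is nilpotent modulo a finite ideal. The ideal is covered by $K^C$ translates of $X$, and $C$ is an absolute constant. This gives a sum-product theorem with a power saving in all commutative rings at once. We also show that a finite $K$-approximate subring of any product of division rings is $K^C$-commensurable with a finite subring, whatever the number of factors and their characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper starts from the rigidity of rings found in the study of their model-theoretic connected components. Our aim is a form of this rigidity with polynomial bounds.

Gismatullin, Jagiella and Krupi\'nski \cite{GJK} defined connected components of rings as a tool for computing Bohr compactifications. They proved that $\bar R^{00}_A=\bar R^0_A$ for every unital ring, although the corresponding equality can fail for the additive group. The theory was continued in \cite{KR}, and Krupi\'nski \cite{Kru} used it to construct locally compact models of approximate subrings. Recall that a subset $X$ of a ring is a \emph{$K$-approximate subring} if $0\in X=-X$ and $(X+X)\cup X\cdot X$ is covered by $K$ additive translates of $X$.

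From these models, Krupi\'nski and Machado \cite{KM} derived a sum-product phenomenon valid in all rings. A finite $K$-approximate subring is covered by $O_K(1)$ cosets of a subring which is nilpotent modulo a finite ideal. Consequently, a finite set $A$ which is far from all such subrings satisfies $|A+A+A\cdot A|\ge f(|A|)|A|$ for some unbounded function $f$. The proof uses compactness and gives no information on $f$. They ask whether the number of cosets can be bounded by a polynomial in $K$ \cite[Problem 1.5]{KM}, and point out that $f$ would then be a power function, as it is in the classical theorems for $\Z$ and for prime fields \cite{ES,BKT}. We obtain a polynomial bound for all commutative rings.

\begin{thmA}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and let $X$ be a finite $K$-approximate subring of a commutative ring, not necessarily unital. Then there are a subring $S$ and a finite ideal $I$ of $S$ such that:
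\begin{enumerate}[(i)]
\item $X$ is covered by $K^C$ additive cosets of $S$;
\item $I$ is covered by $K^C$ additive translates of $X$;
\item $S/I$ is nilpotent.
\end{enumerate}
\end{thmA}

The resulting sum-product theorem with a power saving is Corollary \ref{cor:sp}. When there are no nilpotent elements, the description is complete. Two sets are \emph{$M$-commensurable} if each is covered by $M$ translates of the other.

\begin{thmB}
There is an absolute constant $C$ such that, for $K\ge 2$, every finite $K$-approximate subring of a product of division rings is $K^C$-commensurable with a finite subring. In particular, this holds in every reduced commutative ring.
\end{thmB}

To illustrate Theorem A, let $q$ be any positive integer, and let $A\subseteq\Z/q\Z$ be a non-empty set with $|A+A+A\cdot A|\le K|A|$. Then $q=q_1q_2$ with $q_1,q_2$ coprime and
\[
|A+q_2\Z/q\Z|\le K^C|A|,\qquad |A \bmod \operatorname{rad}(q_2)|\le K^C,
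\]
where $\operatorname{rad}(q_2)$ is the product of the primes dividing $q_2$ (Corollary \ref{cor:zq}).

The closest earlier work with polynomial bounds is that of Tao \cite{Tao}. He treats sets with few zero divisors, and products of division rings with exponents depending on the number of factors. Chang \cite{Cha} obtained a power saving for complex-valued functions which does not depend on the number of factors. Power savings under non-concentration hypotheses are known in $\Z/q\Z$ for squarefree $q$ \cite{BGS} and for all $q$ \cite{Bou}, and in quotients of rings of integers of local and global fields \cite{SG,TZ}. Several of these papers assume only that $A+A$ and $A\cdot A$ are separately small. In general rings a mixed hypothesis, as in \cite{KM}, is necessary (Example \ref{ex}).

We do not settle the problem from \cite{KM} in full. General non-commutative rings are not covered. We give no bound on the nilpotency class of $S/I$, so Theorem A does not contain the multi-scale results of \cite{Bou,SG} on $\Z/p^n\Z$ with $p$ fixed. Also, the ideal in \cite{KM} lies in a bounded sum of products of $X$, whereas ours is only covered by few translates of $X$.

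The proof embeds the ring in a product of local rings. The difficulty is that the number of factors is unbounded, so we cannot afford even a constant loss per factor. In Section \ref{sec:local}, we use the chain rule for entropy, as in \cite{GMT,GGMT}, to distribute the growth of $X$ among the factors. In each factor we apply an entropic version of the argument with quotients of differences from \cite{BKT,Tao}. This produces a projection of $X$ which is dense in a finite ring.

The main new step, in Section \ref{sec:dense}, allows us to treat this dense set as if it were the whole ring. We imitate a uniformly random element one coordinate at a time, following Marton's coupling method \cite{Mar}. Each imitation is wrong in many coordinates. However, several imitations can be arranged to be wrong in \emph{different} coordinates, and then the products of their errors vanish. The use of several copies was suggested by Talagrand's control by several points \cite{Tal}. In Section \ref{sec:main}, we use this device to recover exact homomorphisms and to separate the local factors from each other. No form of Freiman's theorem for large doubling constants is used, and $C$ is effective.

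\section{Preliminaries}

Rings are associative and need not be unital. Local rings are unital and need not be commutative; we write $\bar a$ for the residue of $a$ modulo the maximal ideal $\m$. For an element $x$ or a subset $X$ of a product $\prod_j R_j$, we denote by $x_T$ and $X_T$ the projections to the coordinates in $T$. We also write $R_T=\prod_{j\in T}R_j$, and $x_{<j}$ for the tuple of the coordinates preceding $j$.

Throughout, $X$ is a finite $K$-approximate subring, $K\ge2$, and $k:=\log K$. Constants in the $O$-notation are absolute, except for a dependence shown by a subscript. If a hypothesis contains such a constant, the constants in the conclusion may depend on it. We use the Ruzsa covering lemma \cite{TV}: if $|U+V|\le M|V|$, then $U$ is covered by $M$ translates of $V-V$.

Put $X^{(0)}:=X$ and $X^{(m+1)}:=X^{(m)}+X^{(m)}+X^{(m)}\cdot X^{(m)}$. The next two lemmas are standard.

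\begin{lemma}
The set $X^{(m)}$ is covered by $K^{O_m(1)}$ translates of $X$.
\end{lemma}

\begin{proof}
It is enough to treat the set $X^r$ of $r$-fold products. Suppose that $X^r\subseteq F+X$, where each $f\in F$ has the form $a_1\cdots a_r-x$ with $a_i,x\in X$. Then $X^{r+1}\subseteq FX+X^2$ and $fX\subseteq a_1X^r+X^2\subseteq a_1F+X^2+X^2$. Hence $X^{r+1}$ is covered by $|F|^2$ translates of $X^2+X^2+X^2$, and we conclude by induction.
\end{proof}

From now on, $\XX$ stands for $X^{(m)}$ with an absolute constant $m$, which may increase from one occurrence to the next. Random variables take finitely many values, and $H$ is the Shannon entropy in natural units.

\begin{lemma}\label{lem:basic}
Let $\pi$ be an additive homomorphism on the ambient ring.
\begin{enumerate}[(i)]
\item $|\pi[\XX]|\le K^{O(1)}|\pi[X]|$ and $|\XX\cap\ker\pi|\le K^{O(1)}|X|/|\pi[X]|$.
\item If $z$ is a random element of $\XX$ with $H(z)\ge\log|X|$, then $H(\pi(z))=\log|\pi[X]|+O(k)$.
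\item If $S$ is a subring, then $(X+X)\cap S$ is a $K^{O(1)}$-approximate subring. If $X$ meets $M$ cosets of $S$, then $M$ translates of this set cover $X$.
\item If $L$ is a finite additive subgroup and $|\XX\cap L|\ge K^{-O(1)}|L|$, then $L$ is covered by $K^{O(1)}$ translates of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $|\pi[X]|\cdot|\XX\cap\ker\pi|\le|X+\XX|$. Item (ii) follows from (i), applied to $\XX-\XX$. For (iii), observe that the intersection of a translate of $X$ with a coset of $S$ lies in a translate of $(X+X)\cap S$. Item (iv) follows from the covering lemma.
\end{proof}

If $X$ meets $K^{O(1)}$ cosets of a subring $S$, then by \emph{restricting $X$ to $S$} we mean replacing $X$ by $(X+X)\cap S$ and $K$ by $K^{O(1)}$. This changes the size of each $\pi[X]$ by a factor of at most $K^{O(1)}$. It is enough to prove any of our theorems for the restricted set.

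For random elements $U,V$ of an abelian group, put $\Delta(U,V):=H(U-V)-H(U)$, computed with independent copies. The entropic Ruzsa distance is $d[U;V]=\frac12(\Delta(U,V)+\Delta(V,U))$. The following inequalities are consequences of the submodularity of entropy; see \cite{GMT} and \cite[Appendix A]{GGMT}.

\begin{fact}\label{fact:ruzsa}
\begin{enumerate}[(i)]
\item $\Delta(U,V)\ge\max(0,H(V)-H(U))$.
\item $\Delta(\pi U,\pi V)\le\Delta(U,V)$ for every homomorphism $\pi$.
\item If $V$ is independent of the pair $(U,W)$, then $H(U-W)+H(V)\le H(U-V)+H(V-W)$. In particular, $\Delta$ satisfies the triangle inequality.
\item If $U,V,W$ are independent, then $H(U-V-W)-H(U)\le\Delta(U,V)+\Delta(U,W)$. In particular, $\Delta(U,-U)\le2\Delta(U,U)$.
\end{enumerate}
\end{fact}

We need three more published results.

\begin{fact}[{\cite[Proposition 1.2 and Theorem 1.3]{GMT}}]\label{fact:gmt}
Let $U$ be a random element of an abelian group, and put $d:=d[U;U]$. Write $U_V$ for a uniformly random element of a finite set $V$.
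\begin{enumerate}[(i)]
\item There is a finite set $V$ with $d[U;U_V]=O(d+1)$ and $|V-V|\le e^{O(d+1)}|V|$.
\item If $d$ is below an absolute positive constant, then there is a finite subgroup $L$ with $d[U;U_L]\le12d$.
\end{enumerate}
\end{fact}

\begin{fact}[Shearer's inequality \cite{CGFS}]\label{fact:shearer}
Let $x$ be a random element of a finite product. Let $\Sigma$ be a random set of coordinates, independent of $x$, which contains each $i\in D$ with probability at least $c$. Then $cH(x_D)\le H(x_\Sigma\mid\Sigma)$.
\end{fact}

\begin{fact}[\cite{BLR,BCLR}]\label{fact:blr}
Let $f\colon G\to G'$ be a map between abelian groups, with $G$ finite. If $f(y+y')=f(y)+f(y')$ fails for a proportion $\delta<1/6$ of the pairs $(y,y')$, then $f$ agrees with a homomorphism outside a proportion $2\delta$ of $G$.
\end{fact}

\section{Approximate subrings and local rings}\label{sec:local}

\subsection{Linear conditions which usually hold}

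We will define subrings by many linear conditions, each of which holds on most of $X$. Here we show that they all hold together on a polynomial fraction of $X$, up to translation.

\begin{lemma}\label{lem:sparse}
There is an absolute constant $\eta_0>0$ with the following property. Let $(v,s)$ be a pair of random variables, with $v$ taking values in an abelian group, and let $(v',s')$ be an independent copy. If $v$ agrees with a function of $s$ with probability at least $1-\eta_0$, then
\[
H(v-v'\mid s,s')\ge\tfrac32H(v\mid s).
\]
\end{lemma}

\begin{proof}
Subtracting from $v$ its most likely value given $s$, we may assume that this value is always $0$. Put $p:=\PP(v\ne0\mid s)$, so that $\E p\le\eta_0$. Let $h(s)$ be the entropy of $v$ given the value of $s$. Then $h(s)\ge p\,\ell(p)$, where $\ell(p):=\max(1,\log(1/p))$.

Fix the values of $s$ and $s'$, and define $p'$ from $s'$ in the same way. Let $\xi$ record which of $v,v'$ are non-zero. The pair $(v-v',\xi)$ determines $v$ unless both are non-zero, so $H(v\mid v-v',\xi)\le p'h(s)$.

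Given $v-v'$, two binary choices determine $\xi$: whether both variables are non-zero, and, if exactly one is, which one. A choice with probabilities $t$ and $1-t$ has entropy at most $2\sqrt{t(1-t)}$. So each of the two choices contributes at most $2\sqrt{pp'}$, and $H(\xi\mid v-v')\le4\sqrt{pp'}$.

Averaging over $s,s'$, we get
\[
H(v\mid v-v',s,s')\le\eta_0H(v\mid s)+4(\E\sqrt p)^2 .
\]
By the Cauchy--Schwarz and Markov inequalities,
\[
(\E\sqrt p)^2\le \E[p\,\ell(p)]\;\E[1/\ell(p)]\le H(v\mid s)\Bigl(\sqrt{\eta_0}+\frac2{\log(1/\eta_0)}\Bigr).
\]
For small $\eta_0$, this gives $H(v\mid v-v',s,s')\le\frac12H(v\mid s)$. It remains to note that $H(v-v'\mid s,s')=2H(v\mid s)-H(v\mid v-v',s,s')$.
\end{proof}

We fix $\eta_0$ for the rest of the paper.

\begin{corollary}\label{cor:sparse}
Let $\pi=(\pi_i)_i$ be a finite tuple of additive homomorphisms. Let $z$ be a random element of $\XX$ with $H(z)\ge\log|X|$, and let $s$ be a random variable with $H(s)=O(k)$. If each $\pi_i(z)$ agrees with a function of $s$ with probability at least $1-\eta_0$, then $|\pi[X]|\le K^{O(1)}$.
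\end{corollary}

\begin{proof}
Put $v:=\pi(z)$, and let $(v',s')$ be an independent copy of $(v,s)$. By the chain rule and Lemma \ref{lem:sparse},
\[
H(v-v')\ge\sum_iH(v_i-v_i'\mid s,v_{<i},s',v'_{<i})\ge\tfrac32\sum_iH(v_i\mid s,v_{<i})=\tfrac32H(v\mid s).
\]
By Lemma \ref{lem:basic}, the left hand side is at most $\log|\pi[X]|+O(k)$, while $H(v\mid s)\ge\log|\pi[X]|-O(k)$.
\end{proof}

\subsection{One local ring}

In the next proposition, it is essential that the error $O(\kappa)$ has no constant term, because we will add up many such errors.

\begin{proposition}\label{prop:local}
There is an absolute constant $C_0$ with the following property. Let $(u,s)$ be a pair of random variables, with $u$ taking values in a local ring. Let $(u',s')$ be an independent copy, and let $a$ be a further independent copy of $u$. Put
\[
\kappa:=H(u-u'\mid s,s')+H(u-au'\mid s,s',a)-2H(u\mid s).
\]
If $H(\bar u\mid s)>C_0\kappa$, then there is a finite subring $S$ containing $1$ such that $\PP(u\notin S)\le\eta_0$ and $\log|S|\le H(u\mid s)+O(\kappa)$.
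\end{proposition}

\begin{proof}
The implied constants below do not depend on $C_0$, which is chosen last. Let $U_s$ denote $u$ conditioned on the value of $s$. Put
\[
Q(b):=\E_{s,s'}\Delta(U_s,bU_{s'}),\qquad D(s_0):=\E_s\bigl[\Delta(U_{s_0},U_s)+\Delta(U_s,U_{s_0})\bigr].
\]
Then $\kappa=Q(1)+\E\,Q(u)$ and $\E\,D(s)=2Q(1)$. So we can choose $s_0$ such that $U:=U_{s_0}$ satisfies $D(s_0)+\E\,Q(U)\le2\kappa$. Define
\[
q(b):=\Delta(U,bU),\qquad \bar h:=H(\bar U).
\]
By Fact \ref{fact:ruzsa}, $q(b)\le\Delta(U,U_s)+\Delta(U_s,bU_{s'})+\Delta(U_{s'},U)$. Hence $q(b)\le D(s_0)+Q(b)$. Also, $q(1)\le D(s_0)$. Together with Fact \ref{fact:ruzsa}(i),(ii), this gives
\begin{gather*}
q(1)\le2\kappa,\qquad \E\,q(U)\le2\kappa,\qquad\E\,q(u)\le3\kappa,\\
H(U)\le H(u\mid s)+2\kappa,\qquad \bar h\ge H(\bar u\mid s)-2\kappa>(C_0-2)\kappa .
\end{gather*}
The function $q$ satisfies
\begin{equation}\label{eq:q}
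q(bc)\le q(b)+q(c),\quad q(b+c)\le q(b)+q(c)+q(1),\quad q(-1)\le2q(1),
\end{equation}
and $q(b^{-1})=q(b)$ for units $b$. The first inequality is the triangle inequality through $bU$. For the second, take independent copies $U',U''$ of $U$. Apply Fact \ref{fact:ruzsa}(iii) to $U-bU'$, $U''$ and $cU'$, and then use Fact \ref{fact:ruzsa}(iv).

\begin{claim}
If $q(b)\le\bar h/4$, then $q(b)=O(\kappa)$, and $b=(u_1-u_3)(u_2-u_4)^{-1}$ for some values $u_1,\dots,u_4$ of $U$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $U_1,U_2$ be independent copies of $U$, and put $W:=U_1-bU_2$. Let $(U_3,U_4)$ be a conditionally independent copy of $(U_1,U_2)$ given $W$. Then $U_1-U_3=b(U_2-U_4)$. The mutual information of $U_2$ and $W$ equals $q(b)$, so $H(\bar U_2\mid W)\ge\frac34\bar h$.

Suppose that $\PP(\bar U_2\ne\bar U_4)\le\eta_0$. Then $\bar U_2$ agrees with a function of $W$ with probability at least $1-\eta_0$. Lemma \ref{lem:sparse} gives
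\[
\tfrac98\bar h\le H(\bar U_1-\bar U_2)\le\bar h+2\kappa,
\]
which is false for large $C_0$. So $U_2-U_4$ is a unit with probability more than $\eta_0$. Since $\E\sum_lq(U_l)\le8\kappa$, there is an outcome for which $U_2-U_4$ is a unit and $\sum_lq(U_l)\le8\kappa/\eta_0$. Now apply \eqref{eq:q}.
\end{proof}

Put $S:=\{b:q(b)\le\bar h/4\}$. By the claim and \eqref{eq:q}, $S$ is a finite subring containing $1$, provided that $C_0$ is large. Moreover, $\PP(u\notin S)\le12\kappa/\bar h\le\eta_0$.

It remains to show that $\log|S|\le H(U)+O(\kappa)$. For every random element $U^*$ and every $b\in S$, Fact \ref{fact:ruzsa} gives
\begin{equation}\label{eq:transfer}
\Delta(U^*,bU^*)\le O(\kappa)+2d[U;U^*].
\end{equation}
It also shows that $H(U^*)$ and $H(\bar U^*)$ differ from $H(U)$ and $\bar h$ by at most $2d[U;U^*]$.

Suppose first that $\kappa$ is below a sufficiently small absolute constant. Fact \ref{fact:gmt}(ii) yields a finite subgroup $L$ with $d[U;U_L]=O(\kappa)$. For $b\in S$, \eqref{eq:transfer} gives $\log[L+bL:L]<\log2$, so $bL\subseteq L$. Since $H(\bar U_L)\ge\bar h-O(\kappa)>0$, the group $L$ contains a unit. Therefore $|S|\le|L|\le e^{H(U)+O(\kappa)}$.

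Otherwise $1=O(\kappa)$, and we take $V$ from Fact \ref{fact:gmt}(i). Let $b\in S$. The collision probability of a random variable is at least the exponential of minus its entropy. So, by \eqref{eq:transfer}, the equation $v_1-v_3=b(v_2-v_4)$ has at least $e^{-O(\kappa)}|V|^3$ solutions in $V$. Each coset of $\m$ contains at most
\[
|V-V|/|\bar V|\le e^{O(\kappa)-\bar h}|V|
\]
elements of $V$. Thus at most $e^{O(\kappa)-\bar h}|V|^3$ solutions have $v_2-v_4\in\m$, and for large $C_0$ this is at most half of all solutions. Each of the other solutions determines $b$. Hence $|S|\le e^{O(\kappa)}|V|\le e^{H(U)+O(\kappa)}$.
\end{proof}

\subsection{Many local rings}

\begin{proposition}\label{prop:chain}
Let $r\mapsto(r_j)_{j\le n}$ be a homomorphism from the ambient ring of $X$ to a product of local rings $R_1\times\dots\times R_n$. Let $x$ be uniform on $X$. Then there are a set $T$ of indices and finite subrings $1\in S_j\subseteq R_j$, $j\in T$, such that:
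\begin{enumerate}[(i)]
\item $\sum_{j\notin T}H(\bar x_j\mid x_{<j})=O(k)$;
\item $X_T$ meets $K^{O(1)}$ cosets of $S_T$;
\item $|S_T|\le K^{O(1)}|X_T|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa_j$ be the quantity from Proposition \ref{prop:local} for $(u,s)=(x_j,x_{<j})$. Let $x',a$ be independent copies of $x$. The coordinates of $x-x'$ and of $x-ax'$ preceding $j$ are determined by $x_{<j}$, $x'_{<j}$ and $a$. So the chain rule and Fact \ref{fact:ruzsa}(ii) give
\[
\sum_j\kappa_j\le\Delta(x,x)+\E_a\Delta(x,ax)=O(k).
\]
Let $T$ be the set of $j$ with $H(\bar x_j\mid x_{<j})>C_0\kappa_j$. Then (i) holds. For $j\in T$, take $S_j$ from Proposition \ref{prop:local}. Corollary \ref{cor:sparse}, applied to the maps $r\mapsto r_j+S_j$, gives (ii). Finally,
\[
\log|S_T|\le\sum_{j\in T}H(x_j\mid x_{<j})+O(k)\le H(x_T)+O(k).\qedhere
\]
\end{proof}

\section{Dense subsets of products of finite fields}\label{sec:dense}

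In this section, $E=E_1\times\dots\times E_n$ is a product of finite fields, and $\theta$ is a homomorphism from the ambient ring of $X$ to $E$ such that
\[
|\theta[X]|\ge K^{-O(1)}|E|.
\]
The \emph{weight} of a set $B$ of indices is $w(B):=\log|E_B|$.

\subsection{Making the coordinates almost uniform}

Let $\zeta$ be a random element of $E$, and let $\eta>0$. Given the value of $\zeta_{<j}$, we call $j$ \emph{$\eta$-irregular} if the conditional distribution of $\zeta_j$ is at total variation distance more than $\eta$ from the uniform one.

\begin{lemma}\label{lem:smooth}
For every $\eta\in(0,1)$ there is a random element $z$ of $X^{(O_\eta(1))}$ such that $H(z)\ge\log|X|$ and the set of $\eta$-irregular indices of $\zeta:=\theta(z)$ has expected weight $O_\eta(k)$.
\end{lemma}

\begin{proof}
Choose $m\ge2$ with $2^{1/2-0.4m}\le\eta/4$, and then $\tau>0$ with $46m\sqrt\tau\le\eta/4$. Call a distribution $\nu$ on a field with $q$ elements \emph{rich} if its deficit $D:=\log q-H(\nu)$ is at most $\tau\log q$.

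\begin{claim}
If $t_1,t_1',\dots,t_m,t_m'$ are independent and have rich distributions, then $\sum_lt_lt_l'$ is within total variation distance $\eta/2$ of uniform.
\end{claim}

\begin{proof}[Proof of Claim]
We have $D=\sum_t\nu(t)\log(q\nu(t))$. The negative terms have total size at most $\sum_t\max(0,1/q-\nu(t))\le\sqrt D$, by Pinsker's inequality. Hence the points with $\nu(t)>q^{-0.9}$ have total mass at most $10(D+\sqrt D)/\log q\le23\sqrt\tau$.

Delete these points from each of the $2m$ distributions. For two of the resulting measures $f,g$ and a non-trivial additive character $\chi$, Parseval's identity gives
\[
\Bigl|\sum_{t,t'}f(t)g(t')\chi(tt')\Bigr|\le\sqrt q\,\|f\|_2\|g\|_2\le q^{-0.4}.
\]
So the remaining part of the distribution of $\sum_lt_lt'_l$ has mass at least $1-\eta/4$, and its non-trivial Fourier coefficients have modulus at most $q^{-0.4m}$. It is therefore within $\ell^1$-distance $q^{1/2-0.4m}\le\eta/4$ of a constant function with the same mass.
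\end{proof}

Put $z:=x^0+\sum_{l\le m}x^l\tilde x^l$, where the $2m+1$ inputs are independent and uniform on $X$. Then $H(z)\ge H(x^0)=\log|X|$.

Let $\mathcal B_j$ be the event that, for some input $x$, the conditional distribution of $\theta(x)_j$ given $\theta(x)_{<j}$ is not rich. For one input, the expected deficits add up to $\log|E|-H(\theta(x))$, which is $O(k)$ by Lemma \ref{lem:basic}(ii). By Markov's inequality,
\[
\sum_j\PP(\mathcal B_j)\log|E_j|=O_\eta(k).
\]
Condition on the first $j-1$ coordinates of the images of all inputs. Outside $\mathcal B_j$, the claim shows that $\zeta_j$ is within $\eta/2$ of uniform. Hence $j$ can be $\eta$-irregular only when $\PP(\mathcal B_j\mid\zeta_{<j})>\eta/2$. This has probability at most $2\PP(\mathcal B_j)/\eta$.
\end{proof}

\subsection{Imitating uniformly random elements}

Fix $\eta$ and $z$ as in Lemma \ref{lem:smooth}. For each $j$ and each value of $\zeta_{<j}$, fix a coupling of the uniform distribution on $E_j$ with the conditional distribution of $\zeta_j$, in which the probability of disagreement equals the total variation distance.

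Let $y$ be uniform on $E$. We generate $\zeta_1,\zeta_2,\dots$ in turn, drawing $\zeta_j$ from this coupling conditioned on $y_j$. At the end, we draw $z$ from its distribution conditioned on $\theta(z)=\zeta$. All draws use fresh randomness. We then say that $z$ \emph{follows} $y$. The element $z$ has its original distribution. If $j$ is not $\eta$-irregular, then, given the earlier steps, $\zeta_j\ne y_j$ has probability at most $\eta$.

We will run several processes of this kind side by side. At each step, given everything that happened earlier, we may couple their next moves in any way. This does not change the distribution of any single process. We will use this freedom through the following observation: \emph{$N$ events on $N$ probability spaces, each of probability at most $1/N$, can be made pairwise disjoint by a coupling.} Indeed, represent them by disjoint subintervals of $[0,1]$, and sample each space conditionally on whether its event occurs.

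The first application provides idempotents of $E$ with a prescribed pattern.

\begin{proposition}\label{prop:idem}
Let $t_1,\dots,t_n$ be independent random elements of $\{0,1\}$, possibly constant. There are a random element $e$ of $\XX$ and a random set $B$ of indices such that:
\begin{enumerate}[(i)]
\item $\theta(e)_j=t_j$ for all $j\notin B$;
\item $\E\,w(B)=O(k)$;
\item each $t_j$ is independent of the pair $(t_{<j},\,B\cap\{1,\dots,j\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\eta:=1/6$, and view $t$ as an element of $E$. We run three processes. In the $r$-th one, $y^r$ is uniform, $z^r$ follows $y^r+t$, and $\tilde z^r$ follows $y^r$. Put $b_r:=z^r-\tilde z^r$.

At step $j$, we first put $j$ into $B$ if it is irregular for one of the six copies of $z$. Then we reveal $t_j$. Both $y_j^r$ and $y^r_j+t_j$ are uniform given $t_j$ and the earlier steps. If $j\notin B$, each of the three events $\theta(b_r)_j\ne t_j$ has conditional probability at most $1/3$, and we make them disjoint. Items (ii) and (iii) are clear. Put
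\[
e:=b_1b_2+b_1b_3+b_2b_3-2b_1b_2b_3 .
\]
Over a field, this polynomial equals $0$ when two of its arguments equal $0$, and equals $1$ when two of them equal $1$. This gives (i).
\end{proof}

The second application concerns the following \emph{test}. Let $y^1,y^2,y^3$ be independent and uniform on $E$, and put $y^4:=y^1+y^2$ and $y^5:=y^1y^2+y^3$. All five elements are uniform. Let $z^l$ follow $y^l$, using independent randomness for $l=1,\dots,5$. Define
\[
\alpha:=z^4-z^1-z^2,\qquad\beta:=z^5-z^1z^2-z^3 .
\]

\begin{lemma}\label{lem:test}
Let $N$ be a positive integer, and let $\eta=1/(5N)$. There are copies $(\alpha_r,\beta_r)_{r\le N}$ of $(\alpha,\beta)$ and a random set $B$ with $\E\,w(B)=O_N(k)$ such that, for $r\ne r'$, both $\theta(\alpha_r\alpha_{r'})$ and $\theta(\beta_r\beta_{r'})$ are supported on $B$.
\end{lemma}

\begin{proof}
Run $N$ tests side by side. Put $j$ into $B$ if it is irregular for one of the $5N$ copies of $z$. Say that a test fails at step $j$ if $\theta(z^l)_j\ne y^l_j$ for some $l$. If it does not fail, then $\theta(\alpha)_j=\theta(\beta)_j=0$. For $j\notin B$, each test fails with conditional probability at most $1/N$, and we make these $N$ events disjoint.
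\end{proof}

\section{The structure of approximate subrings}\label{sec:main}

\subsection{Products of division rings}

\begin{theorem}\label{thm:div}
Let $X$ be a finite $K$-approximate subring of a finite product $\prod_iF_i$ of division rings. Then there is a finite commutative subring $S$ such that $|S|\le K^{O(1)}|X|$ and $X$ meets $K^{O(1)}$ cosets of $S$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:chain}. The resulting rings $E_j:=S_j$, $j\in T$, are finite fields, by Wedderburn's theorem. Since the maximal ideals are zero, item (i) of that proposition gives $|X_T|\ge K^{-O(1)}|X|$.

Restrict $X$ to the subring $R':=\{r:r_T\in E\}$, where $E:=\prod_{j\in T}E_j$. Let $\theta\colon R'\to E$ be the projection. We are now in the setting of Section \ref{sec:dense}, and Lemma \ref{lem:basic}(i) gives
\begin{equation}\label{eq:ker}
|\XX\cap\ker\theta|\le K^{O(1)}.
\end{equation}
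Fix an integer $N\ge\max(300,19/\eta_0)$, and put $\eta:=1/(5N)$. Let $x$ be uniform on $X$.

\begin{claim}
There is a set $D$ of indices with $|X_D|\le K^{O(1)}$ such that $\PP(\alpha_i\ne0)\le2/N$ and $\PP(\beta_i\ne0)\le2/N$ for all $i\notin D$.
\end{claim}

\begin{proof}[Proof of Claim]
Consider an outcome of the coupling from Lemma \ref{lem:test}. Let $\gamma$ be one of the products $\alpha_r\alpha_{r'}$ or $\beta_r\beta_{r'}$, where $r\ne r'$. Then $\gamma X\subseteq\XX$, and $\theta[\gamma X]$ is supported on $B$. By \eqref{eq:ker}, $|\gamma X|\le K^{O(1)}e^{w(B)}$. Since the $F_i$ are division rings, $|\gamma X|=|X_{\supp\gamma}|$. Thus the projection of $x$ to $\supp\gamma$ has entropy at most $w(B)+O(k)$.

Let $\Sigma$ be the union of the supports of all these products, and take $x$ independent of $\Sigma$. Then $H(x_\Sigma\mid\Sigma)=O(k)$. Put $D:=\{i:\PP(i\in\Sigma)\ge1/N\}$. By Fact \ref{fact:shearer}, $H(x_D)=O(k)$, so $|X_D|\le K^{O(1)}$.

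If $i\notin\Sigma$, at most one $\alpha_r$ is non-zero at $i$. So, for $i\notin D$, the expected number of such $r$ is at most $2$. Each $\alpha_r$ has the distribution of $\alpha$, whence $\PP(\alpha_i\ne0)\le2/N$. The same argument applies to $\beta$.
\end{proof}

Let $z$ follow a uniform $y\in E$, and put $\zeta:=\theta(z)$. Fix $i\notin D$, and let $f(y)$ be the most likely value of $z_i$ given $y$. Given $y^1,y^2,y^3$, the variables $z^4_i$ and $z_i^1+z_i^2$ are independent. They agree with overall probability at least $1-2/N$. Hence $\PP(z_i\ne f(y))\le2/N$.

It follows that $f(y^1+y^2)=f(y^1)+f(y^2)$ fails with probability at most $8/N$. By Fact \ref{fact:blr}, there is an additive homomorphism $\sigma_i\colon E\to F_i$ with
\begin{equation}\label{eq:sigma}
\PP(z_i\ne\sigma_i(y))\le18/N .
\end{equation}
Using $\beta$, we see that the biadditive map $\sigma_i(y^1y^2)-\sigma_i(y^1)\sigma_i(y^2)$ is non-zero with probability at most $74/N<1/4$. A non-zero biadditive map is non-zero on at least a quarter of all pairs. So $\sigma_i$ is a ring homomorphism. Since $F_i$ has no zero divisors, $\sigma_i$ depends on at most one coordinate of $E$.

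Let $T^*$ be the set of those $j\in T$ which are irregular with probability more than $\eta$. Then $w(T^*)=O(k)$, so $s:=(y_{T^*},\zeta_{T^*})$ has entropy $O(k)$. For $j\in T\setminus T^*$, we have $\PP(\zeta_j\ne y_j)\le2\eta\le1/N$.

For $i\notin D$, define $\pi_i(r):=r_i-\sigma_i(\theta(r))$. By \eqref{eq:sigma}, $\pi_i(z)=\sigma_i(y)-\sigma_i(\zeta)$ with probability at least $1-18/N$. If $\sigma_i$ depends on a coordinate in $T^*$, this difference is a function of $s$. Otherwise it is zero with probability at least $1-1/N$. So Corollary \ref{cor:sparse} applies, and $(\pi_i)_{i\notin D}$ takes $K^{O(1)}$ values on $X$.

Therefore $X$ meets $K^{O(1)}$ cosets of the subring
\[
S:=\{r\in R': r_D=0\text{ and }r_i=\sigma_i(\theta(r))\text{ for all }i\notin D\}.
\]
The map $\theta$ is injective on $S$. So $S$ is commutative, and $|S|\le|E|\le K^{O(1)}|X|$.
\end{proof}

\begin{proof}[Proof of Theorem B]
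Consider the finite sets $J$ of coordinates for which $X\to X_J$ is injective. For each such $J$, Theorem \ref{thm:div} gives a subset $Y\subseteq X$ with $|Y|\ge K^{-O(1)}|X|$ such that $(Y-Y)_J$ generates a ring of size at most $K^{O(1)}|X|$. Since $X$ has finitely many subsets, one $Y$ works for a cofinal family of sets $J$.

The ring $S$ generated by $Y-Y$ then has size at most $K^{O(1)}|X|$. By the covering lemma, $X$ is covered by $K^{O(1)}$ translates of $Y-Y\subseteq S$. By Lemma \ref{lem:basic}(iv), $S$ is covered by $K^{O(1)}$ translates of $X$. For the last assertion, recall that a reduced commutative ring embeds in a product of fields.
\end{proof}

\subsection{Products of local rings}

\begin{theorem}\label{thm:loc}
The conclusion of Theorem A holds for every finite $K$-approximate subring of a finite product $R$ of local rings with nilpotent maximal ideals.
\end{theorem}

We begin with a reduction. Apply Theorem \ref{thm:div} to the image $\bar X$ of $X$ in the product of the residue division rings. This gives a finite reduced commutative subring, which is a product $E=E_1\times\dots\times E_n$ of finite fields. Restrict $X$ to the preimage $A$ of $E$ in $R$.

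The primitive idempotents of $E$ are vectors of zeros and ones, so they lift to central idempotents of $A$. Therefore
\[
A=A_0\times A_1\times\dots\times A_n,
\]
where $A_0$ is nilpotent and, for $j\ge1$, $A_j$ is a local ring with a nilpotent maximal ideal $\m_j$ and residue field $E_j$. Moreover, $|\bar X|\ge K^{-O(1)}|E|$, so Section \ref{sec:dense} applies with $\theta$ the residue map. For the rest of this subsection, coordinates refer to this decomposition, sets of indices are subsets of $\{1,\dots,n\}$, and $x$ is uniform on $X$.

We will use the following observation twice. Let $\rho$ be the projection to some of the factors of $A$, and let $Z$ be a set of indices. Suppose that $c$ is $e$ or $1-e$ for some $e\in\XX$, that multiplication by $c$ is injective on $\rho[A]$, and that $\bar c_j=0$ for $j\in Z$. Put $\pi(r):=(\rho(r),\bar r_Z)$. Then $\pi[cX]$ has $|\rho[X]|$ elements, all with second coordinate $0$. Hence $|\pi[X+cX]|\ge|\rho[X]|\cdot|\bar X_Z|$. Since $X+cX\subseteq\XX$ and $\bar X_Z$ is dense in $E_Z$, we get
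\begin{equation}\label{eq:indep}
|\pi[X]|\ge K^{-O(1)}\,|\rho[X]|\cdot|E_Z| .
\end{equation}

To apply Proposition \ref{prop:chain}, we need the residues to remain unpredictable when the earlier coordinates are known in full. For a set $P$ of indices, write $P_{<j}:=\{i\in P:i<j\}$ and
\[
\lambda_j(P):=\log|E_j|-H(\bar x_j\mid x_P).
\]
This quantity is non-negative and increases with $P$.

\begin{lemma}\label{lem:halves}
There is a partition $\{1,\dots,n\}=P\sqcup Z\sqcup B$ such that
\[
w(B)+\sum_{j\in P}\lambda_j(P_{<j})+\sum_{j\in Z}\lambda_j(Z_{<j})=O(k).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:idem} with fair coins $t_j$. Put $P:=\{j\notin B:t_j=1\}$ and $Z:=\{j\notin B:t_j=0\}$. In every outcome, $e$ is a unit on $P$ and has zero residue on $Z$. By \eqref{eq:indep} and Lemma \ref{lem:basic}(ii),
\[
\sum_{j\in Z}H(\bar x_j\mid x_P)\ge H(\bar x_Z\mid x_P)\ge w(Z)-O(k),
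\]
where the entropies are computed with $P$ and $Z$ held fixed. Therefore
\[
\sum_{j\in Z}\lambda_j(P_{<j})\le\sum_{j\in Z}\lambda_j(P)=O(k).
\]
By Proposition \ref{prop:idem}(iii), the coin $t_j$ is independent of the pair consisting of $P_{<j}$ and the event $j\notin B$. So
\[
\E\sum_{j\in P}\lambda_j(P_{<j})=\E\sum_{j\in Z}\lambda_j(P_{<j})=O(k).
\]
Using $1-e$ in place of $e$, we get the same bound with $P$ and $Z$ interchanged. Since also $\E\,w(B)=O(k)$, some outcome is as required.
\end{proof}

The next lemma turns a dense projection of $X$ into a finite subring which is covered by few translates of $X$. We identify a ring $S_Q\subseteq A_Q$ with a subring of $A$, by putting $0$ in the other coordinates.

\begin{lemma}\label{lem:absorb}
Let $Q$ be a set of indices, and let $S_j\subseteq A_j$, $j\in Q$, be finite subrings. Assume that $X_Q$ meets $K^{O(1)}$ cosets of $S_Q$ and that $|S_Q|\le K^{O(1)}|X_Q|$. Then there is $Q'\subseteq Q$ with $w(Q\setminus Q')=O(k)$ such that $S_{Q'}$ is covered by $K^{O(1)}$ translates of $X$.
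\end{lemma}

\begin{proof}
After restricting $X$, we may assume that $X_Q\subseteq S_Q$. Let $\rho$ be the projection to $A_0\times\prod_{j\notin Q}A_j$.

Let $Y$ consist of the elements of $X+X$ whose residues vanish outside $Q$. It is a $K^{O(1)}$-approximate subring, and $|\bar Y_Q|\ge K^{-O(1)}|E_Q|$ by the pigeonhole principle. Apply Proposition \ref{prop:idem} to $Y$ and $E_Q$, with all $t_j=1$. We obtain $e\in\XX$ and $B_1\subseteq Q$ with $w(B_1)=O(k)$ such that $\rho(e)$ is nilpotent and $\bar e_j=1$ for $j\in Q\setminus B_1$.

Multiplication by $1-e$ is injective on $\rho[A]$, so \eqref{eq:indep} holds with $Z=Q\setminus B_1$. Hence the elements of some fibre of $\rho$ in $X$ have at least $K^{-O(1)}|E_Q|$ different residues on $Q$. Taking differences, we see that the approximate subring $Y':=(X+X)\cap\ker\rho$ satisfies $|\bar Y'_Q|\ge K^{-O(1)}|E_Q|$.

Apply Proposition \ref{prop:idem} again, this time to $Y'$. We obtain $e'\in\XX$ and $B\subseteq Q$ with $w(B)=O(k)$ such that $\rho(e')=0$ and $e'_j$ is a unit for each $j\in Q':=Q\setminus B$.

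Let $W:=\{r\in X+X:r_B=0\}$. By the pigeonhole principle,
\[
|W_{Q'}|\ge|X_Q|/|S_B|\ge K^{-O(1)}|S_{Q'}|.
\]
The set $e'W$ vanishes outside $Q'$, so it is contained in $\XX\cap S_{Q'}$, and it has $|W_{Q'}|$ elements. We conclude by Lemma \ref{lem:basic}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Take $P,Z,B$ from Lemma \ref{lem:halves}. Apply Proposition \ref{prop:chain} to the projection onto $A_P$, obtaining $T\subseteq P$ and finite subrings $S_j$. Then
\[
w(P\setminus T)=\sum_{j\in P\setminus T}\bigl(\lambda_j(P_{<j})+H(\bar x_j\mid x_{P_{<j}})\bigr)=O(k).
\]
Lemma \ref{lem:absorb} gives $Q_1\subseteq T$ with $w(P\setminus Q_1)=O(k)$ such that $S_{Q_1}$ is covered by $K^{O(1)}$ translates of $X$. Also, $X_{Q_1}$ meets $K^{O(1)}$ cosets of $S_{Q_1}$. In the same way, we obtain $Q_2\subseteq Z$ and rings $S_j$ for $j\in Q_2$.

Put $Q:=Q_1\cup Q_2$ and
\[
I:=S_Q=S_{Q_1}+S_{Q_2},\qquad S:=A_0\times\prod_{j\in Q}S_j\times\prod_{j\notin Q}\m_j .
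\]
Then $I$ is a finite ideal of $S$, it is covered by $K^{O(1)}$ translates of $X$, and $S/I$ is nilpotent. The complement of $Q$ has weight $O(k)$, so $X$ meets $K^{O(1)}$ cosets of $S$.
\end{proof}

\subsection{Commutative rings and the sum-product phenomenon}

\begin{proof}[Proof of Theorem A]
Let $\langle X\rangle$ be the subring generated by $X$, and let $R_1$ be its unitization. This is a finitely generated commutative ring, so it is Noetherian. Take a primary decomposition $0=\mathfrak q_1\cap\dots\cap\mathfrak q_r$, where $\mathfrak q_i$ is $\mathfrak p_i$-primary. Then $R_1$ embeds in $\prod_i(R_1/\mathfrak q_i)_{\mathfrak p_i}$, and each factor is a local ring with a nilpotent maximal ideal. Apply Theorem \ref{thm:loc}, and intersect the resulting $S$ and $I$ with $\langle X\rangle$.
\end{proof}

\begin{corollary}\label{cor:sp}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and let $A$ be a non-empty finite subset of a commutative ring with $|A+A+A\cdot A|\le K|A|$. Then there are a subring $S$ and a finite ideal $I$ of $S$ such that $S/I$ is nilpotent, $A$ meets at most $K^C$ cosets of $S$, and $|A+I|\le K^C|A|$.

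In particular, suppose that $|A|^{\varepsilon/C}\ge2$. Then either
\[
|A+A+A\cdot A|>|A|^{1+\varepsilon/C},
\]
or there are such $S$ and $I$ for which $|A+I|\le|A|^{1+\varepsilon}$ and some coset of $S$ contains at least $|A|^{1-\varepsilon}$ elements of $A$.
\end{corollary}

\begin{proof}
Put $B:=A\cup A\cdot A$ and $X:=A-A$. Then $|A+B|\le2K|A|$, and $(X+X)\cup X\cdot X\subseteq B+B-B-B$. By the Pl\"unnecke--Ruzsa inequality \cite{TV} and the covering lemma, $X$ is a $(2K)^5$-approximate subring and $|A+X|\le K^{O(1)}|A|$. Now apply Theorem A.
\end{proof}

\begin{corollary}\label{cor:zq}
In Corollary \ref{cor:sp}, suppose that the ring is $\Z/q\Z$. Then $q=q_1q_2$ with $q_1,q_2$ coprime, $|A+q_2\Z/q\Z|\le K^C|A|$, and $A$ meets at most $K^C$ classes modulo $\operatorname{rad}(q_2)$.
\end{corollary}

\begin{proof}
Write $S=d\Z/q\Z$ with $d\mid q$. Let $q_2$ be the largest divisor of $q$ composed of primes dividing $d$. Then $S\subseteq\operatorname{rad}(q_2)\Z/q\Z$. All sufficiently high powers of $S$ equal $q_2\Z/q\Z$, so this ideal is contained in $I$.
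\end{proof}

\begin{example}\label{ex}
(1) The polynomial bound cannot be improved, except for the value of $C$. The set $\{-N,\dots,N\}\subseteq\Z$ is an $O(N)$-approximate subring. The only subring of $\Z$ which is nilpotent modulo a finite ideal is $\{0\}$.

(2) In Corollary \ref{cor:sp}, it is not enough to assume that $A+A$ and $A\cdot A$ are separately small. Let $R_0$ be a ring with $N$ elements and zero multiplication, and let $A:=R_0\times\{1,\dots,N\}\subseteq R_0\times\Z$. Then $|A+A|\le2|A|$ and $|A\cdot A|\le|A|$. However, by (1), every admissible $S$ is contained in $R_0\times\{0\}$, so $A$ meets at least $N$ of its cosets.
\end{example}

Commutativity was used only to embed the ring in a product of local rings. We end with two parts of the problem from \cite{KM} which our method does not reach.

\begin{question}
Does Theorem A hold for all rings? In particular, does it hold for $M_n(\mathbb C)$ with an exponent independent of $n$?
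\end{question}

\begin{question}
In Theorem A, can one also require that $S/I$ has nilpotency class $O(\log K)$ and that $I\subseteq X^{(m)}$ for an absolute constant $m$?
\end{question}

\end{document}
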